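\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[The Kohn-Laplacian determines the CR sphere]{The spectrum of the Kohn-Laplacian determines the CR sphere in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

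\begin{abstract}
We prove that a closed strictly pseudoconvex pseudohermitian manifold whose Kohn-Laplacian on functions has the spectrum of the standard sphere $\Sph^{2n+1}$, $n\ge1$, is the standard sphere. Nothing is assumed about curvature, torsion, topology or embeddability, and only the large eigenvalues are used. More generally, a manifold isospectral to a quotient of the sphere is such a quotient. In dimension three, integrality of the large eigenvalues already forces zero torsion and constant curvature.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $(M,\theta)$ is a closed connected strictly pseudoconvex pseudohermitian manifold of dimension $2n+1\ge 3$, with volume form $dv=\theta\wedge(d\theta)^n$, and $\Box_b=\bar\partial_b^*\bar\partial_b$ is its Kohn-Laplacian on functions. Away from zero, the spectrum of $\Box_b$ consists of isolated eigenvalues of finite multiplicity \cite{BG,BE}. The basic example is the unit sphere $\Sph^{2n+1}$ with $\theta_0=i\bar\partial|z|^2$, where $\Box_b$ acts on spherical harmonics of bidegree $(p,q)$ by $q(p+n)$ \cite{Fo}.

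Much of the work on this spectrum aims at recognizing the sphere. Chanillo, Chiu, and Yang \cite{CCY} bounded the first positive eigenvalue $\lambda_1$ from below in terms of curvature. Equality in the bound singles out the sphere, by Li, Son, and Wang \cite{LSW} for $n\ge2$ and by Case and Yang \cite{CY} for $n=1$. Li, Lin, and Son \cite{LLS} bounded $\lambda_1$ from above on hypersurfaces of $\CC^{n+1}$ and deduced that $\lambda_1$ distinguishes the sphere among normalized real ellipsoids; see also \cite{LS}. These characterizations need a curvature bound or a special defining function.

It is natural to ask whether the whole spectrum recognizes the sphere with no hypothesis at all. Heat expansions on CR manifolds were constructed by Beals, Greiner, and Stanton \cite{BGS}, and Stanton \cite{St} studied the resulting invariants. For $\Box_b$ on functions, the inverse problem has been studied within the class of quotients of the sphere \cite{FKP,GLR}. The Riemannian counterpart was settled by Tanno \cite{Tan} up to dimension six and, as far as we know, is open in higher dimensions. For projective space among K\"ahler manifolds, see the recent preprint of Liu and Xu \cite{LX}.

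Our main result answers the CR question in all dimensions. By a \emph{space form} we mean a quotient $(\Sph^{2n+1}/\Gamma,\theta_0)$, where $\Gamma\subset U(n+1)$ is finite and acts freely.

\begin{theorem}\label{thm:main}
Suppose that the Kohn-Laplacians of $(M,\theta)$ and of a space form $\Sph^{2n+1}/\Gamma$, $n\geq1$, have the same eigenvalues, with multiplicities, in some half-line $(\Lambda,\infty)$. Then $(M,\theta)$ is isomorphic to a space form $\Sph^{2n+1}/\Gamma'$ with $|\Gamma'|=|\Gamma|$.
\end{theorem}

One cannot conclude that $\Gamma'$ is conjugate to $\Gamma$, because Gutierrez, Lauret, and Rossetti \cite{GLR} found isospectral space forms which are not CR equivalent. Taking $\Gamma$ trivial, we obtain the following.

\begin{corollary}
If the positive spectrum of $\Box_b$ on $(M,\theta)$, counted with multiplicities, is that of $\Sph^{2n+1}$, then there is a CR diffeomorphism $F\colon M\to\Sph^{2n+1}$ with $F^*\theta_0=\theta$.
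\end{corollary}

In dimension three, there is a rigidity statement which ignores multiplicities.

\begin{theorem}\label{thm:three}
If $\dim M=3$ and all sufficiently large eigenvalues of $\Box_b$ are integers, then $(M,\theta)$ has zero torsion and constant Webster curvature.
\end{theorem}

For $n\ge2$, integrality does not force constant curvature, as circle bundles over $(\mathbb{P}^1)^n$ show (see Section~\ref{sec:trace}).

Tanno's method rests on the positivity of a heat coefficient. We compute the corresponding invariant $a_2$ of $\Box_b$ in Theorem~\ref{thm:trace}, and it is not definite. For $n=2$, in the notation of Section~\ref{sec:high}, it is
\[
a_2=\Big\langle \varrho^2+\tfrac13|E|^2-\big(\tfrac{\pi^2}{60}-\tfrac1{12}\big)|S|^2-\tfrac14|A|^2\Big\rangle .
\]
The missing information comes from arithmetic. At high frequency $\Box_b$ splits into Landau levels, indexed by $q$. Under the hypothesis of Theorem~\ref{thm:main} the Reeb flow is periodic and, for infinitely many $q$, the operators $\Box_b/q$ and $\overline{\Box}_b/(q+n)$ have their spectra on level $q$ in translates of $\ZZ$. We join these two operators by a path along which the spectral gaps stay open. The vanishing of the spectral flow gives two integral identities for curvature and torsion. Under these identities $a_2$ becomes a definite expression times a rational polynomial in $\pi^2$, and this factor is nonzero because $\pi$ is transcendental.

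The link between Landau levels and the Reeb flow goes back to Melrose \cite{Me} and to Colin de Verdi\`ere, Hillairet, and Tr\'elat \cite{CHT,CdV}, for three-dimensional sub-Laplacians. The link between clustered spectra, periodic flows and averaging is due to Duistermaat and Guillemin \cite{DG} and Weinstein \cite{Wei}; see \cite{BdMG} for Toeplitz operators.

Section~\ref{sec:high} collects the analytic tools, and Section~\ref{sec:trace} computes the trace expansions. In Section~\ref{sec:level} we relate the eigenvalues on a level to a holonomy along the Reeb orbits. The integral identities and Theorem~\ref{thm:three} are proved in Section~\ref{sec:identity}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\section{The Kohn-Laplacian at high frequency}\label{sec:high}
Let $T$ be the Reeb field, $\phi_t$ its flow, $\nabla$ the Tanaka--Webster connection and $\nb$ its $(0,1)$ part. We write $A$ for the torsion, $S$ for the Chern--Moser tensor, $E$ for the trace-free Ricci tensor, and $R=n(n+1)\varrho$ for the scalar curvature. Thus
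\[
|R_{\alpha\bar\beta\gamma\bar\delta}|^2=|S|^2+\tfrac{4}{n+2}|E|^2+2n(n+1)\varrho^2,
\]
and $S=E=0$ if $n=1$. Put $\av{\psi}=(2\pi)^{-n-1}\int_M\psi\,dv$. The sphere has $\varrho=1$ and $\av1=1$. Set
\[
D=-i\nabla_T,\qquad P_\sigma=\Box_b+\sigma D\quad(0\le\sigma\le n),\qquad \Delta=P_{n/2}.
\]
Complex conjugation takes $D$ to $-D$ and $P_\sigma$ to $P_{n-\sigma}$. In particular $P_n=\overline\Box_b$, and $2\Delta$ is the sub-Laplacian.

In counting orders, horizontal derivatives have order one and $D$ has order two. The Ricci identities \cite{Lee} show that $[D,Q]$ has order at most that of $Q$, and that $\nb(\nb^*\nb)-(\nb^*\nb+D)\nb$ has order one on tensors. By induction, on functions,
\begin{align}
\nb^{j}P_\sigma&=\big(\nb^*\nb+(j+\sigma)D\big)\nb^{j}+(\text{order } j),\label{e:ladder}\\
(\nb^{j})^*\nb^{j}&=\Box_b(\Box_b-D)\cdots(\Box_b-(j-1)D)+(\text{order } 2j-2).\label{e:product}
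\end{align}

Let $h>0$ be small, and let $\|u\|_m$ be the Folland--Stein norm of order $m$ in which each horizontal derivative carries a factor $h^{1/2}$. Then \cite{FS}
\begin{equation}\label{e:FS}
\|u\|_{m+2}\le C_m(\|h\Delta u\|_m+\|u\|).
\end{equation}
For a family of sections, $u=O(h^a)$ means $\|u\|_m=O(h^a)$ for all $m$, and $u=o(1)$ means $\|u\|\to0$. By interpolation, if $u=O(1)$ and $\|u\|=O(h^a)$, then $u=O(h^{a'})$ for all $a'<a$. Likewise, if $u=O(1)$ and $u=o(1)$, then every $\|u\|_m$ tends to zero.

A \emph{cutoff} is a real function $\chi$ with $\chi'\in C_c^\infty(\RR)$. In forming $\chi(hD)$ we always multiply the Fourier transform $\hat\chi(t)$ by $\vartheta(ht)$, where $\vartheta$ is a fixed even bump function equal to $1$ near $0$. This changes $\chi$ by $O(h^\infty)$ in the Schwartz space, and only short times of the Reeb flow are involved. If $Q$ is $h^{m/2}$ times a differential operator of order $m$, Taylor's formula for $e^{itD}Qe^{-itD}$ gives
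\begin{equation}\label{e:comm}
\chi(hD)Qu=\sum_{j<N}\frac{h^j}{j!}(\mathrm{ad}_D^jQ)\,\chi^{(j)}(hD)u+O(h^N)\qquad\text{for } u=O(1).
\end{equation}
The same formula shows that $\chi(hD)$ is uniformly bounded in each norm $\|\cdot\|_m$.

\begin{lemma}\label{lem:gap}
Let $s>0$. Let $\mathcal I$ be an open interval, possibly unbounded, containing none of the points $0$, $s/(j+\sigma)$, $-s/(j+n-\sigma)$, $j=0,1,\dots$. Suppose that $u=O(1)$ and that $\chi(hD)(hP_\sigma-s)u=O(h^\infty)$ for all cutoffs $\chi$ supported in $\mathcal I$. Then $\chi(hD)u=O(h^\infty)$ for all such $\chi$, locally uniformly in $(s,\sigma)$.
\end{lemma}
\begin{proof}
By conjugation we may assume $\mathcal I\subset(0,\infty)$. Choose $j$ so that the last factor of $p(\tau)=\prod_{i=0}^{j-1}(s-(i+\sigma)\tau)$ is negative on $\mathcal I$ and the others are positive. Suppose that $v=\chi(hD)u$ is $O(h^a)$ for all $\chi$ as above; this holds for $a=0$. By \eqref{e:comm}, $(hP_\sigma-s)v=O(h^{a+1})$. Hence, by \eqref{e:product},
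\[
0\le h^j\|\nb^jv\|^2=(p(hD)v,v)+O(h^{2a+1})\le-c\|v\|^2+O(h^{2a+1}),\qquad c>0.
\]
So $v=O(h^{a+1/4})$, and we iterate.
\end{proof}

Since $P_0$ and $P_n$ are not hypoelliptic, we work with
\[
L_\sigma=h\Delta+(\sigma-\tfrac n2)\,g(hD).
\]
Here $g\in C_c^\infty(\RR)$ is real and odd, and $g(\tau)=\tau$ on an interval $(-C_0,C_0)$, which we take large enough to contain the supports of the compactly supported cutoffs in use. On the ranges of these cutoffs, $L_\sigma=hP_\sigma+O(h^\infty)$. By \eqref{e:FS}, the unit vectors in the spectral subspace of $L_\sigma$ for a bounded interval are $O(1)$. By Sobolev embedding, the dimension of this subspace is at most a power of $1/h$.

\begin{lemma}\label{lem:compare}
Let $\sigma\in\{0,n\}$. Let $F=F_h$ be supported in $[s_0,s_1]\subset(0,\infty)$, with Lipschitz constant at most a power of $1/h$. If $\chi_0\in C_c^\infty$ equals $1$ on $[-2s_1,2s_1]$, then
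$F(hP_\sigma)=\chi_0(hD)F(L_\sigma)+O(h^\infty)$ in trace norm.
\end{lemma}
\begin{proof}
We may assume $\sigma=0$. There are Heisenberg pseudodifferential operators $N$ and $\Pi$, of orders $-2$ and $0$, such that $N\Box_b+\Pi-I$ and $\Pi\Box_b$ are smoothing \cite[\S25]{BG}. This does not require embeddability; see \cite[\S4]{Tak}. Hence unit vectors in the spectral subspace of $h\Box_b$ for $[s_0,s_1]$ are $O(1)$, and its dimension is at most a power of $1/h$.

Take $f\in C_c^\infty(0,2s_1)$ equal to $1$ on $[s_0,s_1]$. If $h\Box_bu=su$ with $\|u\|=1$ and $s\in[s_0,s_1]$, Lemma~\ref{lem:gap} gives $u=\chi_0(hD)u+O(h^\infty)$. So $(L_0-s)u=O(h^\infty)$ and $f(L_0)\chi_0(hD)u=u+O(h^\infty)$. Taking adjoints,
\[
F(h\Box_b)=F(h\Box_b)\chi_0(hD)f(L_0)+O(h^\infty).
\]
If $L_0v=sv$ with $\|v\|=1$ and $s\in\operatorname{supp}f$, then Lemma~\ref{lem:gap} and \eqref{e:comm} give $(h\Box_b-s)\chi_0(hD)v=O(h^\infty)$. So the right side above is $\chi_0(hD)F(L_0)+O(h^\infty)$.
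\end{proof}

A \emph{Darboux chart} at $x$ identifies $\theta$ near $x$ with the standard contact form near the origin of the Heisenberg group, and matches the two complex structures at that point. We write $\epsilon\cdot(z,t)=(\epsilon z,\epsilon^2t)$. The next proposition uses the rescaling method of \cite{DLM}.

\begin{proposition}\label{prop:kernel}
Let $f\in C_c^\infty(\RR)$, and let $\chi\in C_c^\infty(\RR)$ or $\chi=1$. The following hold uniformly in $x$, in $\sigma$, and for $f$ in bounded sets.
\begin{enumerate}[(i)]
\item Modulo $O(h^\infty)$, the function $\chi(hD)f(L_\sigma)\delta_x$ is supported in a Darboux chart at $x$, and its value at $\sqrt h\cdot y$ is $h^{-n-1}G_x(\sqrt h,y)$. Here $\epsilon\mapsto G_x(\epsilon,\cdot)$ is smooth with values in the Schwartz space, and $G_x(0,\cdot)$ is $U(n)$-invariant and independent of $x$.
\item There are Schwartz functions $W_j$, independent of $\chi$, such that
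\[
\tr\chi(hD)f(L_\sigma)=\sum_{j=0}^2h^{j-n-1}\int\chi(\tau)W_j(\tau)\,d\tau+o(h^{1-n}).
\]
With coefficients independent of $M$, the function $W_0$ is a multiple of $\av1$, $W_1$ is a multiple of $\av\varrho$, and $W_2$ is a linear combination of $\av{\varrho^2}$, $\av{|E|^2}$, $\av{|S|^2}$, $\av{|A|^2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the chart, $T=\partial_t$ and $\Delta=-\sum X_ia^{ij}X_j$, with left-invariant horizontal fields $X_i$. Shrink the chart, and extend $a^{ij}$ so that it is everywhere close to $a^{ij}(0)$ and constant outside a compact set. With $\epsilon=\sqrt h$, the rescaled operator is
\[
L^\epsilon=-\textstyle\sum X_i\,a^{ij}(\epsilon\cdot y)X_j+(\sigma-\tfrac n2)g(-i\partial_t).
\]
It satisfies the Folland--Stein estimates uniformly for $|\epsilon|\le1$. Commuting repeatedly with the coordinate functions, we see that $(L^\epsilon-z)^{-1}$ gains two derivatives in all polynomially weighted Folland--Stein spaces, with norm at most a power of $|\operatorname{Im}z|^{-1}$ for bounded $z$. The $\epsilon$-derivatives of $L^\epsilon$ have order two and polynomially bounded coefficients. Write $f(s)=(s+i)^{-N}f_N(s)$ with $N$ arbitrary, and apply the Helffer--Sj\"ostrand formula \cite[Ch.~8]{DS} to $f_N$. It follows that $f(L^\epsilon)\delta_0$ is a smooth Schwartz-valued function of $\epsilon$.

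Now cut off $(L^\epsilon-z)^{-1}\delta_0$ and transplant it to $M$. By its rapid decay, it solves the resolvent equation for $L_\sigma$ up to $O(h^\infty)$ in a fixed negative Sobolev norm, with polynomial dependence on $|\operatorname{Im}z|^{-1}$. The Helffer--Sj\"ostrand formula, \eqref{e:FS} and interpolation give (i), with $G_x=\chi(-i\partial_t)f(L^\epsilon)\delta_0$.

The trace is $h^{-n-1}\int G_x(\sqrt h,0)\,dv+O(h^\infty)$. The coefficient of $\epsilon^j$ in $G_x(\epsilon,0)$ is the integral of $\chi$ against a Schwartz function, obtained by Fourier transform in $t$. It is a universal polynomial of weight $j$ in the jets of $a^{ij}$, and does not depend on the chart. Construct the chart from pseudohermitian normal coordinates \cite{JL} by Moser's method. Then these jets are universal polynomials in the curvature, the torsion and their covariant derivatives. By $U(n)$-invariant theory, as in \cite[\S8]{BGS}, the coefficient is a combination of complete contractions of weight $j$. There are none of odd weight, and only $R$ has weight two. In weight four there are the four quadratic invariants listed, together with linear terms, which are divergences. This proves (ii).
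\end{proof}

\section{Trace formulas}\label{sec:trace}
To an integer $q\ge0$ we attach the numbers
\begin{gather*}
r(q)=\frac{(q+1)\cdots(q+n-1)}{(n-1)!},\qquad \mu=q+\frac n2,\qquad d=q+\sigma,\qquad a=\sigma-\frac n2,\\
b=q(q+n),\qquad b_1=\frac{b}{n(n+1)},\qquad b_2=\frac{b(b-n-1)}{n(n+1)(n+2)(n+3)} .
\end{gather*}

\begin{proposition}\label{prop:level}
Let $\chi\in C_c^\infty(0,C_0)$, $f\in C_c^\infty(\RR)$ and $F(\tau,s)=\chi(\tau)f(s)$. Then, up to $o(h^{1-n})$,
\begin{multline*}
\tr\chi(hD)f(L_\sigma)=\sum_{q\ge0}\frac{r(q)}{n!\,h^{n+1}}\int_0^\infty\Big\{\av1F+\frac h\tau\av\varrho\big((n+1)\mu F+b\,\tau F_s\big)\\
+\frac{h^2}{\tau^2}\big(p_0F+p_1\tau F_s+p_2\tau^2F_{ss}+p_3\tau F_\tau+p_4\tau^2F_{\tau\tau}\big)\Big\}\tau^n\,d\tau,
\end{multline*}
where $F$ and its derivatives are evaluated at $s=(q+\sigma)\tau$, and
\begin{align*}
p_0={}&\Big(\tfrac{(n-1)(n+2)}2\mu^2-\tfrac{n(n-1)(n-2)}{24}\Big)\av{\varrho^2}-\tfrac{n+1+12b_1}{6(n+2)}\av{|E|^2}\\
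&+\tfrac{1-12b_1}{24}\av{|S|^2}+(n-1)\big(b_1+\tfrac{n-2}{24}\big)\av{|A|^2},\\
p_1={}&(n+1)\mu b\av{\varrho^2}+\tfrac{2\mu b_1}{n+2}\av{|E|^2}-\tfrac d4\big(2b_1+1+\tfrac{2a\mu}{n}\big)\av{|A|^2},\\
p_2={}&\tfrac{b^2}2\av{\varrho^2}+\tfrac{2\mu^2b_1}{(n+2)^2}\av{|E|^2}+\tfrac{b_2}{2}\av{|S|^2},\\
p_3={}&-\tfrac14\big(2b_1+1+\tfrac{2\mu^2+4a\mu}{n}\big)\av{|A|^2},\qquad p_4=\tfrac14(2b_1+1)\av{|A|^2}.
\end{align*}
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:kernel}(ii), it suffices to check the formula on examples which separate the four invariants. In each example only finitely many $q$ contribute, and Poisson summation replaces the sum over Fourier modes by an integral, up to $O(h^\infty)$. We divide all traces by $\av1$.

\emph{The sphere.} Where $D=k>0$, the operator $P_\sigma$ has the eigenvalues $kd+b$, with multiplicities
\[
\frac{r(q)}{n!}(k+2\mu)\prod_{i=1}^{n-1}(k+q+i).
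\]
Expanding in $k$ gives the first line of the formula and the coefficients of $\av{\varrho^2}$.

\emph{Circle bundles over $(\mathbb P^1)^n$, $n\ge2$.} Give the factors constant curvatures $R_i$ with $2/R_i\in\mathbb N$. The associated circle bundle has
\[
A=0,\quad R=\textstyle\sum R_i,\quad N:=\sum R_i^2=|E|^2+\frac{R^2}n,\quad |S|^2=\frac{n-2}{n+2}|E|^2+\frac{n-1}{n(n+1)}R^2 .
\]
For $q_1+\dots+q_n=q$, put $\mu_i=q_i+\frac12$ and $e_i=\frac12q_i(q_i+1)$. Separating variables, we find the eigenvalues $kd+\sum R_ie_i$, with normalized multiplicities $\frac1{n!}\prod(k+R_i\mu_i)$. For $i\neq j$, the averages over the $r(q)$ multi-indices are
\[
\overline{\mu_i\mu_j}=b_1+\tfrac14,\quad \overline{\mu_ie_i}=3\,\overline{\mu_ie_j}=\tfrac{3\mu b_1}{n+2},\quad \overline{e_ie_j}=b_2,\quad \overline{e_i^2}=6b_2+b_1 .
\]
Hence $p_3=p_4=0$ and
\[
p_0=\tfrac12(R^2-N)(b_1+\tfrac14),\quad p_1=(R^2+2N)\tfrac{\mu b_1}{n+2},\quad p_2=\tfrac12\big(R^2b_2+N(5b_2+b_1)\big).
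\]
Equal $R_i$ give the coefficients of $\av{|S|^2}$, and unequal $R_i$ then give those of $\av{|E|^2}$.

\emph{A tube.} Let $M=\{x+iy:|y|=1\}\subset\CC^{n+1}/2\pi\ZZ^{n+1}$ and $\theta=-\frac12y\cdot dx$. This is a quotient of a degenerate real ellipsoid. Take an orthonormal frame $v_\alpha$ of $\Sph^n$ with connection forms $\omega_\beta{}^\alpha$, and put $\theta^\alpha=\frac12v_\alpha\cdot(dy-i\,dx)$. Then
\[
d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha},\qquad d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha+i\theta\wedge(\theta^\alpha+\theta^{\bar\alpha}).
\]
So $|A|^2=n$ and $R_{\alpha\bar\beta\gamma\bar\delta}=\delta_{\alpha\beta}\delta_{\gamma\delta}+\delta_{\alpha\delta}\delta_{\beta\gamma}-\delta_{\alpha\gamma}\delta_{\beta\delta}$, whence
\begin{equation}\label{e:tube}
\varrho=\tfrac n{n+1},\qquad E=0,\qquad |S|^2=\tfrac{n(n-1)(n+2)}{n+1}.
\end{equation}
On a Fourier mode in $x$ of length $\xi$ we have $D=2\xi\cos\varphi$ and $\Delta=\Delta_{\Sph^n}+\xi^2\sin^2\varphi$, where $\varphi$ is a polar angle and $\Delta_{\Sph^n}\ge0$. Only $\xi\asymp1/h$ and the nondegenerate well $\varphi=0$ contribute to the trace. There the eigenvalues and eigenfunctions are given to all orders by formal perturbation theory \cite[Ch.~4]{DS}.

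Put $t=2\xi(1-\cos\varphi)$, and write an eigenfunction as $e^{-t/2}G(t)\sin^l\varphi$ times a spherical harmonic of degree $l$ on $\Sph^{n-1}$. Let $m=l+\frac n2-1$ and $\mathcal N=-t\partial_t^2+(t-m-1)\partial_t$. Then $P_\sigma$ acts on $G$ as
\[
4\xi\mathcal N+2\xi(m+1+a)+l(l+n-1)+\big[(m+1)(t\partial_t-t)-t\mathcal N-at\big].
\]
The Laguerre polynomial $G_j=L_j^{m}$ satisfies $\mathcal NG_j=jG_j$. With $q=2j+l$, the bracket maps it to
\[
(j+1)(j+m+1+a)G_{j+1}-\big(\tfrac12\mu^2+\tfrac12(m+1)^2+a\mu\big)G_j+(j+m)(j+a)G_{j-1}.
\]
Let $k=2\xi-\mu$ and $Y=\mu^2-m^2+1$. Second order perturbation theory gives the eigenvalue
\[
kd+e-\frac{(Y+2a\mu)d}{4k}+O(k^{-2}),\qquad e=\mu^2-\frac Y2-\frac{n(n-2)}4.
\]
The mean of $D$ in this state is the $\sigma$-derivative of the eigenvalue, which is $k-(Y+2\mu^2+4a\mu)/4k+O(k^{-2})$. The variance of $D=2\xi-t$ is $Y/2+O(k^{-1})$, by the Laguerre recursion. The normalized density of modes is $(k+\mu)^n\,dk/n!$. Averaging over the $r(q)$ states with $2j+l=q$, we obtain
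\begin{gather*}
p_0=\tbinom n2\mu^2,\qquad p_1=n\mu\bar e-\tfrac d4(\bar Y+2a\mu),\qquad p_2=\tfrac12\overline{e^2},\\
p_3=-\tfrac14(\bar Y+2\mu^2+4a\mu),\qquad p_4=\tfrac14\bar Y.
\end{gather*}
The numbers $Z=Y-2\mu$ and $Z(Z-4\mu+8)$ are the eigenvalues of $|x|^2\sum\partial_i^2$ and $|x|^4(\sum\partial_i^2)^2$ on homogeneous polynomials of degree $q$ on $\RR^n$. Taking traces in the monomial basis, their averages are $\frac{2q(q-1)}{n+1}$ and $\frac{8q(q-1)(q-2)(q-3)}{(n+1)(n+3)}$. This gives
\[
\bar Y=n(2b_1+1),\qquad \bar e=n^2b_1,\qquad \overline{e^2}=\bar e^2+b_2|S|^2 .
\]
Subtracting the known contributions of \eqref{e:tube} and dividing by $n$, we get the coefficients of $\av{|A|^2}$.
\end{proof}

For a Laurent polynomial $P=\sum P_mq^m$, define
\[
\cZ(P)=-P_0+2\sum_{m\ge1}\zeta(2m)P_{-2m}.
\]
Since $\zeta(2m)\in\mathbb Q\,\pi^{2m}$ and $\pi$ is transcendental,
\begin{equation}\label{e:pi}
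\cZ(P)\neq0\quad\text{if $P$ has rational coefficients and $P_0\ne0$.}
\end{equation}
Put
\[
c_2(q,\sigma)=p_0-\frac{n-1}{d}\,p_1+\frac{n(n-1)}{d^2}\,p_2 .
\]

\begin{theorem}\label{thm:trace}
Let $c_0=\av1$, $c_1=\big(q-\binom n2\big)\av\varrho$ and $c_2=c_2(q,0)$. For $f\in C_c^\infty(0,\infty)$,
\[
\tr f(h\Box_b)=\frac1{n!}\sum_{j=0}^2a_jh^{j-n-1}\int f(s)s^{n-j}ds+o(h^{1-n}),\qquad a_j=\cZ\big(q^{j-n-1}r(q)c_j\big).
\]
In particular, the large eigenvalues determine $n$, $\av1$, $\av\varrho$ and $a_2$. Moreover, the coefficient of $q^{n-2}$ in $r(q)c_2$ is zero.
\end{theorem}
\begin{proof}
Let $\chi_1$ be an even cutoff which is $0$ near the origin and $1$ near infinity. By Lemma~\ref{lem:compare} and Proposition~\ref{prop:kernel}, the coefficient of $h^{j-n-1}$ is the limit of $\int\chi_0(\tau)\chi_1(\tau/\epsilon)W_j(\tau)\,d\tau$ as $\epsilon\to0$. We treat $j=2$; the other cases are the same with fewer terms. By Proposition~\ref{prop:level}, the integral over $\tau>0$ is the sum over $q\ge1$ of
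\begin{equation}\label{e:term}
\frac{r(q)}{n!\,q^{n-1}}\int\Big\{\Big(p_0f+\frac{p_1}qsf'+\frac{p_2}{q^2}s^2f''\Big)\chi_1(x)+\big(p_3x\chi_1'(x)+p_4x^2\chi_1''(x)\big)f\Big\}s^{n-2}ds,
\end{equation}
where $x=s/(\epsilon q)$ and $\sigma=0$. By conjugation, the integral over $\tau<0$ is given by Proposition~\ref{prop:level} with $\sigma=n$. The substitution $(q,\sigma)\mapsto(-n-q,n-\sigma)$ changes the signs of $\mu,d,a,p_1$, fixes the other $p_i$, and multiplies $r$ by $(-1)^{n-1}$. Also $r(q)=0$ for $-n<q<0$. So the integral over $\tau<0$ is the sum of \eqref{e:term} over $q\le-1$.

If $\psi\in C_c^\infty(\RR)$ is constant near $0$, the Euler--Maclaurin formula gives
\[
\sum_{q\ge1}q^m\psi(\epsilon q)=\zeta(-m)\psi(0)+C\epsilon^{-m-1}+o(1)\qquad(m\neq-1),
\]
while for $m=-1$ the sum is $-\psi(0)\log\epsilon+O(1)$. In the sum over $q\ne0$ the odd powers of $q$ cancel. The limit exists, so it equals the constant term. Since $\zeta(0)=-\frac12$ and $\zeta$ vanishes at the negative even integers, integration by parts in $s$ gives the formula for $a_2$. The integral over $\tau>0$ has a limit by itself, so it contains no term in $\log\epsilon$; this is the last assertion. Finally, $a_0$ is a positive multiple of $\av1$, and $a_1$ is a nonzero multiple of $\av\varrho$ by \eqref{e:pi}.
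\end{proof}

\section{The Kohn-Laplacian on a Landau level}\label{sec:level}
Fix $q\ge1$, and put $K=K_\sigma=L_\sigma/(hd)$. Let $I_j=[1-j\eta,1+j\eta]$, with $\eta>0$ small in terms of $q$ and $n$. Take a cutoff $0\le\chi\le1$ supported in $I_3$ and equal to $1$ on $I_2$, and write $\chi$ also for $\chi(hD)$. Let $\cH$ be the spectral subspace of $hK$ for $I_1$. All estimates in this section are uniform in $\sigma$ and over unit vectors $u,u'\in\cH$.

By Lemma~\ref{lem:gap} and \eqref{e:comm},
\begin{equation}\label{e:level}
[K,\chi]u=O(h^\infty),\qquad(\chi^2-\chi)u=O(h^\infty),\qquad hD\chi u=\chi\, hKu+o(1).
\end{equation}
For the last relation, cut $I_1$ into $N$ equal intervals. On the spectral subspace of each one, $hD\chi-\chi hK$ has norm at most $C/N+O(h^\infty)$. So its norm on $\cH$ is at most $CN^{-1/2}+o(1)$. It follows also that $h(\Box_b-qD)\chi u=o(1)$.

Let $V=\Sym^q(T^{0,1}M)^*$, a bundle of rank $r(q)$. Define $B\colon\cH\to C^\infty(M,V)$ and an operator $\cK_\sigma$ on $V$ by
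\[
Bu=\frac{h^{q/2}}{\sqrt{q!}}\Sym\nb^q\chi\,(hK)^{-q/2}u,\qquad \cK_\sigma=D+\frac{\cR}{d},\qquad \cR=\sum_i\mathrm{Ric}_{(i)}+\sum_{i<j}\mathrm{Rm}_{(ij)}.
\]
Here $\mathrm{Ric}_{(i)}$ is the Ricci tensor acting on the $i$th index, and $\mathrm{Rm}_{(ij)}$ is the curvature tensor acting on the $i$th and $j$th indices. The endomorphism $\cR$ is Hermitian; on the sphere it equals $q(q+n)$.

\begin{lemma}\label{lem:reduce}
We have $(Bu,Bu')=(\chi u,\chi u')+o(1)$, $\|h^{1/2}\nb Bu\|_1=O(h)$, and
\begin{equation}\label{e:reduce}
BKu=\cK_\sigma Bu+h^{1/2}\nb^*Z+o(1)\qquad\text{for some $Z$ with }\|Z\|_1=O(1).
\end{equation}
\end{lemma}
\begin{proof}
The tensor $\nb^qv$ is symmetric up to an operator of order $q-2$ applied to $v$. So the first claim follows from \eqref{e:product} and \eqref{e:level}.

Define $Xu=h^{(q+1)/2}\nb^{q+1}\chi u$ on $\cH$. Take a cutoff $\tilde g\ge1-4\eta$ with $\tilde g(\tau)=\tau$ on $I_3$. By \eqref{e:ladder}, \eqref{e:comm} and \eqref{e:level},
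\begin{equation}\label{e:X}
XL_\sigma u=\big(h\nb^*\nb+(d+1)\tilde g(hD)\big)Xu+O(h).
\end{equation}
Choose a unit vector $u$ with $X^*Xu=\|X\|^2u$, and pair \eqref{e:X} with $Xu$. We get
\[
\big((d+1)(1-4\eta)-(1+\eta)d-o(1)\big)\|X\|^2\le Ch\|X\|,
\]
so $\|X\|=O(h)$. For any $u$, pairing \eqref{e:X} with $Xu$ now gives $h\|\nb Xu\|^2=O(h^2)$. We also have $\|hDXu\|=O(h)$, and $\|\nabla^{1,0}w\|^2=\|\nb w\|^2+n(Dw,w)+O(\|w\|^2)$ for every tensor $w$. Hence $\|Xu\|_1=O(h)$, which proves the second claim.

For \eqref{e:reduce} we need the terms of order exactly $q$ in \eqref{e:ladder}, with $j=q$. Moving a $(0,1)$ derivative past the $(1,0)$ derivative in $\Box_b$ produces curvature, acting on the contracted index and on the indices already moved. After symmetrization these terms add up to $\cR\Sym\nb^q$. The other terms of order $q$ come from commuting $\nb$ with $\nb$ or with $D$. They are contractions of $A_{\bar\alpha\bar\beta}$ with $\nabla^{1,0}\nb^{q-1}$ or with $D\nb^{q-2}$. A term of the first kind is $\nb^*$ applied to an operator of order $q-1$, up to order $q-1$. A term of the second kind reduces to the first kind: by \eqref{e:ladder} and $h(\Box_b-qD)\chi u=o(1)$, the tensor $v=h^{(q-2)/2}\nb^{q-2}\chi u$ satisfies $2hDv=h\nb^*\nb v+o(1)$. Finally, $\nb^*\nb Bu$ has the form $h^{1/2}\nb^*Z$ with $\|Z\|_1=O(1)$, by the second claim. Terms of order less than $q$ contribute $O(h^{1/2})$.
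\end{proof}

Let $f\ne0$ be real, smooth and supported in the interior of $I_1$. Put $u_x=h^{(n+1)/2}f(hK)\delta_x\in\cH$. By Proposition~\ref{prop:kernel}(i), $\|u_x\|$ is bounded and $Bu_x$ concentrates at $x$, with a $U(n)$-equivariant limiting profile. Since $V_x$ is irreducible under $U(n)$, every continuous endomorphism $U$ of $V$ satisfies
\begin{equation}\label{e:schur}
(UBu_x,Bu_x)\to c_f\,\tr U(x)/r(q),
\end{equation}
where $c_f>0$ does not depend on $x$.

\begin{lemma}\label{lem:period}
For fixed $t$, the measure $|Be^{itK}u_x|^2dv$ tends weakly to $c_f\delta_{\phi_{-t}(x)}$. If the large eigenvalues of $\Box_b$ are integers, then $\phi_{2\pi}=\mathrm{id}$.
\end{lemma}
\begin{proof}
Let $w_t=Be^{itK}u_x$ and $\psi_t=\psi\circ\phi_t$, with $\psi\in C^\infty(M)$ real. Differentiate $(\psi_tw_t,w_t)$ using \eqref{e:reduce}. The terms with $\cK_\sigma$ cancel the term with $\partial_t\psi_t$. The terms with $Z$ are $o(1)$, because $h^{1/2}\nb(\psi_tw_t)=o(1)$. So $(\psi_tw_t,w_t)\to c_f\psi(x)$, which is the first claim. For the second, take $q=1$ and $\sigma=0$. Lemma~\ref{lem:compare} gives $w_{2\pi}=w_0+o(1)$, so $\phi_{-2\pi}(x)=x$.
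\end{proof}

For the rest of this section assume $\phi_{2\pi}=\mathrm{id}$. The operator $e^{it\cK_\sigma}$ is induced by a unitary bundle map covering the Reeb flow, so $e^{2\pi i\cK_\sigma}$ is a unitary endomorphism of $V$.

\begin{proposition}\label{prop:holonomy}
There is a continuous function $\beta\colon M\to U(1)$, independent of $q$ and $\sigma$, such that $\cU_\sigma=\beta e^{2\pi i\cK_\sigma}$ has the following property. If $u\in\cH$ is a unit vector and $(K-\kappa)u=o(1)$ with $\kappa\in\RR$, then
\[
\cU_\sigma Bu=e^{2\pi i\kappa}Bu+o(1).
\]
\end{proposition}
\begin{proof}
Let $J_t$ be the push-forward of the CR structure by $\phi_t$. Using a Darboux chart at $x$, extend $J_t(x)$ to a left-invariant CR structure on the Heisenberg group. Let $\bar\partial_t^x$ be its Cauchy--Riemann operator and $\Pi_t$ its Szeg\H{o} projection. In each Schr\"odinger representation with positive frequency, $\Pi_t$ is the projection onto one Gaussian. After a dilation, this loop of rank one projections does not depend on the frequency. Therefore $\dot\Pi_t$ is bounded, and Kato's parallel transport \cite{Ka}, defined by $\dot Y_t=[\dot\Pi_t,\Pi_t]Y_t$ and $Y_0=I$, acts at time $2\pi$ on the range of $\Pi_0$ by a scalar. We call this scalar $\beta(x)$. For any differentiable family $v_t$,
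\begin{equation}\label{e:kato}
\frac{d}{dt}\,Y_t^{-1}\Pi_tv_t=Y_t^{-1}\big(\Pi_t\dot v_t+\Pi_t\dot\Pi_t(1-\Pi_t)v_t\big).
\end{equation}

Put $w_t=e^{it(\kappa-\cK_\sigma)}Bu$, and let $\nb_t$ be the transport of $\nb$ by $e^{-it\cK_\sigma}$. Its principal part is the Cauchy--Riemann operator of $J_t$. By Lemma~\ref{lem:reduce}, for $0\le t\le2\pi$,
\[
h^{1/2}\nb_tw_t=o(1),\qquad \dot w_t=h^{1/2}\nb_t^*Z_t+o(1),\qquad (hD-h\kappa)w_t=o(1),
\]
with $\|w_t\|_1$ and $\|Z_t\|_1$ bounded. Take a partition of unity $\sum\psi_j^2=1$, with $\psi_j$ supported in a ball of radius $\epsilon$ about a point $x_j$. Trivialize $V$ unitarily on the Darboux chart at $x_j$, and let $v_t=\psi_jw_t$. Freezing the coefficients at $x_j$, and using $\Pi_t(\bar\partial^{x_j}_t)^*=0$, we get
\[
\|h^{1/2}\bar\partial_t^{x_j}v_t\|+\|\Pi_t\dot v_t\|\le C\epsilon\, m_j(t)+o(1),\qquad m_j(t)=\|\psi_jw_t\|_1+\|\psi_jZ_t\|_1 .
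\]
At frequency $\tau$, the nonzero spectrum of the model Kohn-Laplacian is at least $|\tau|$. Up to $o(1)$, the frequencies of $v_t$ exceed $1/2h$. Hence $\|(1-\Pi_t)v_t\|\le C\epsilon\, m_j(t)+o(1)$ as well. Integrating \eqref{e:kato},
\[
\|v_{2\pi}-\beta(x_j)v_0\|\le C\epsilon\Big(m_j(0)+m_j(2\pi)+\int_0^{2\pi}m_j\,dt\Big)+o(1).
\]
Derivatives of $\psi_j$ carry a factor $h^{1/2}$, so $\sum_jm_j(t)^2\le C+o(1)$ with $C$ independent of $\epsilon$. Square, sum over $j$, and let $h\to0$ and then $\epsilon\to0$. We obtain $w_{2\pi}=\beta w_0+o(1)$, as required.
\end{proof}

\begin{corollary}\label{cor:fourier}
As $h\to0$, the ratio $\tr\big(\chi^2f(hK)^2e^{itK}\big)/\tr\big(\chi^2f(hK)^2\big)$ tends to $0$ if $\phi_t\ne\mathrm{id}$. If $t=2\pi m$ with $m\in\mathbb N$, it tends to the mean value over $M$ of $\tr(\cU_\sigma^m)/r(q)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:reduce}, $h^{n+1}$ times the numerator is $\int_M(Be^{itK}u_x,Bu_x)\,dv+o(1)$. The Reeb flow is a circle action, so the fixed set of $\phi_t\neq\mathrm{id}$ has measure zero. Thus the first claim follows from Lemma~\ref{lem:period}.

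For the second, sum over an orthonormal eigenbasis of $\cH$, which has $O(h^{-n-1})$ elements. By Proposition~\ref{prop:holonomy}, the numerator is, up to $o(h^{-n-1})$,
\[
\sum f(h\kappa)^2(\cU^m_\sigma Bu,Bu)=h^{-n-1}\int_M(\cU_\sigma^mBu_x,Bu_x)\,dv.
\]
Now apply \eqref{e:schur}.
\end{proof}

\section{An integral identity and proof of Theorem~\ref{thm:three}}\label{sec:identity}
Let $\nu(\sigma)=\frac bn\big(\frac1q-\frac1d\big)$. It increases from $0$ to $1$ on $[0,n]$, and
\begin{equation}\label{e:path}
\cK_\sigma=\cK_0-\nu(\sigma)\,n\cR/b .
\end{equation}
Put $\bar\varrho=\av\varrho/\av1$ and
\[
\mathcal V=\av{(\varrho-\bar\varrho)^2},\qquad\mathcal E=\av{|E|^2},\qquad\mathcal S=\av{|S|^2},\qquad\mathcal A=\av{|A|^2}.
\]

\begin{proposition}\label{prop:identity}
Assume that the large eigenvalues of $\Box_b$ are integers, and let $q\ge1$. Suppose that for some $c\in\mathbb Q$ the endomorphism $e^{2\pi ic\nu(\sigma)}\cU_\sigma-I$ has norm at most $\frac12$ for all $\sigma\in[0,n]$, and vanishes for $\sigma=0$ and $\sigma=n$. Then
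\begin{multline}\label{e:identity}
n\mathcal V+\frac{\mathcal A}2=\frac{n\,\mathcal S}{(n+1)(n+2)(n+3)}+\frac{2(n-2)\,\mathcal E}{(n+1)(n+2)^2}\\
+\frac{n}{q(q+n)}\left(\frac{n^2\,\mathcal E}{(n+1)(n+2)^2}-\frac{\mathcal S}{(n+2)(n+3)}\right).
\end{multline}
\end{proposition}
\begin{proof}
Put $\tilde K=K_\sigma+c\nu(\sigma)$. Let $u$ be a unit eigenfunction of $\tilde K$ with eigenvalue $\kappa$, where $h\kappa\in I_{1/2}$. Suppose that $\|\chi u\|\ge h^N$ for some fixed $N$. By \eqref{e:level}, $u'=\chi u/\|\chi u\|$ satisfies $(\tilde K-\kappa)u'=O(h^\infty)$ and $\chi u'=u'+O(h^\infty)$. We apply Proposition~\ref{prop:holonomy} to the projection of $u'$ to $\cH$. For small $h$ it shows that
\begin{equation}\label{e:cluster}
\operatorname{dist}(\kappa,\ZZ)<\tfrac14\quad(0\le\sigma\le n),\qquad\operatorname{dist}(\kappa,\ZZ)=O(h^\infty)\quad(\sigma=0,n).
\end{equation}
At the endpoints the proposition gives only $o(1)$. But there $u'$ is also a quasimode of $\Box_b$ or $\overline\Box_b$, so $\kappa$ is within $O(h^\infty)$ of $d^{-1}\ZZ+c\nu$. This set has bounded denominators, and the stronger estimate follows.

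Take $f\geq0$ smooth, nonzero and supported in $I_{1/4}$. Take $\psi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. Define
\[
\Theta(x)=\sum_{k\in\ZZ}\psi(x-k)\int_k^xf(hy)\,dy,\qquad \Xi(\sigma)=\tr\big(\chi\,\Theta(\tilde K)\big).
\]
The function $\Theta$ vanishes on $\ZZ$, and $\Theta'(x)=f(hx)$ within distance $\frac14$ of $\ZZ$. By \eqref{e:cluster}, $\Xi(0)$ and $\Xi(n)$ are $O(h^\infty)$, and $\chi\Theta'(\tilde K)=\chi f(h\tilde K)+O(h^\infty)$. In an eigenbasis of $\tilde K$,
\[
\Xi'(\sigma)=\sum_{i,j}\frac{\Theta(\kappa_i)-\Theta(\kappa_j)}{\kappa_i-\kappa_j}\,(\partial_\sigma\tilde K)_{ij}\,\chi_{ji},\qquad \partial_\sigma\tilde K=\frac{h^{-1}g(hD)-K}{d}+\frac{cb}{nd^2}.
\]
The divided difference is $\Theta'(\kappa_i)+O(|\kappa_i-\kappa_j|)$, and the error vanishes unless one of the two eigenvalues is in the support of $\Theta$. By the first relation in \eqref{e:level} and the Cauchy--Schwarz inequality, the error contributes $O(h^\infty)$. Consequently
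\begin{equation}\label{e:flux}
\int_0^n\tr\big(\chi f(h\tilde K)\,\partial_\sigma\tilde K\big)\,d\sigma=O(h^\infty).
\end{equation}

We evaluate this trace with Proposition~\ref{prop:level}, which extends by linearity to finite sums of products. Let $\tilde f(x)=f(x+hc\nu)$, and use the test functions $\chi(\tau)\tilde f(s/d)(\tau-s/d)/d$ and $\chi(\tau)\tilde f(s/d)$. Only level $q$ contributes. For the first function, on the ray $s=(q+\sigma)\tau$,
\[
F=F_{\tau\tau}=0,\qquad F_\tau=\tilde f/d,\qquad F_s=-\tilde f/d^2,\qquad F_{ss}=-2\tilde f'/d^3.
\]
After one integration by parts, the trace in \eqref{e:flux} becomes
\[
\frac{r(q)}{n!}\int\tilde f(hk)\big(C_1k^n+C_2k^{n-1}\big)dk+o(h^{-n}),
\]
where
\[
C_1=\frac b{d^2}\Big(\frac cn\av1-\av\varrho\Big),\qquad C_2=-\frac{p_1}{d^2}+\frac{2np_2}{d^3}+\frac{p_3}d+\frac{c\av\varrho}{n}\Big(\frac{(n+1)\mu b}{d^2}-\frac{nb^2}{d^3}\Big).
\]
At leading order, \eqref{e:flux} gives $c=n\bar\varrho$. Then $C_1$ vanishes for every $\sigma$, and the next order gives $\int_0^nC_2\,d\sigma=0$. Substituting the $p_i$,
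\begin{equation}\label{e:C2}
C_2=\Big(\frac{nb^2}{d^3}-\frac{(n+1)\mu b}{d^2}\Big)\mathcal V+\Big(\frac{4n\mu^2b_1}{(n+2)^2d^3}-\frac{2\mu b_1}{(n+2)d^2}\Big)\mathcal E+\frac{nb_2}{d^3}\mathcal S-\frac{\mu}{2n}\mathcal A .
\end{equation}
Now use $\int_0^nd^{-2}d\sigma=n/b$, $\int_0^nd^{-3}d\sigma=n\mu/b^2$ and $\mu^2=b+n^2/4$. Dividing by $\mu$, we obtain \eqref{e:identity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $n=q=1$. By Lemma~\ref{lem:period}, $\phi_{2\pi}=\mathrm{id}$. The bundle $V$ has rank one, so \eqref{e:path} gives
\[
\cU_\sigma=e^{-i\nu(\sigma)G}\,\cU_0,\qquad G=\frac12\int_0^{2\pi}R\circ\phi_t\,dt.
\]
Apply Lemma~\ref{lem:compare} and Corollary~\ref{cor:fourier} with $(\sigma,t)=(0,2\pi)$ and $(1,4\pi)$. They show that the unimodular functions $\cU_0$ and $\cU_1^2$ have mean value $1$, so both equal $1$. Since $M$ is connected, $G$ is a constant $2\pi c$ with $c\in\frac12\ZZ$. Proposition~\ref{prop:identity} now gives $\mathcal V+\mathcal A/2=0$.
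\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Let $M_0=\Sph^{2n+1}/\Gamma$. By Theorem~\ref{thm:trace}, $M$ has dimension $2n+1$, $\av1=1/|\Gamma|$ and $\bar\varrho=1$, and $M$ and $M_0$ have the same $a_2$. By Lemma~\ref{lem:period}, their Reeb flows have least periods $2\pi/\omega$ and $2\pi/\omega_0$, with $\omega,\omega_0\in\mathbb N$. We first use the multiplicities to find the holonomy at the two ends of the path.

\begin{lemma}\label{lem:ends}
If $q\equiv1$ modulo $(n+1)\omega\omega_0$, then $\cU_0=I$ and $\cU_n^{n+1}=I$ on level $q$.
\end{lemma}
\begin{proof}
Index the levels of $\Box_b$ by the integers $\ell\ge1$ and $\ell\le-n$. For $\ell\ge1$ we mean level $\ell$ with $\sigma=0$. For $\ell\le-n$ we mean the complex conjugate of level $|\ell|-n$ with $\sigma=n$. In both cases $d=|\ell|$. The index $\ell=-n$ corresponds to $(q,\sigma)=(0,n)$; Section~\ref{sec:level} applies to it without change, since $d>0$.

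Fix $N$. For $|\ell|\le N$ put $\chi_\ell=\chi(\ell hD)$, with $\eta$ so small that these cutoffs have disjoint supports. Let $f$ be as in Corollary~\ref{cor:fourier}. By Proposition~\ref{prop:level} and Theorem~\ref{thm:trace},
\[
\frac{\tr\big(\chi_\ell^2f(h\Box_b)^2\big)}{\tr f(h\Box_b)^2}\to m_\ell:=\frac{\ell^{-n-1}r(\ell)}{\cZ(q^{-n-1}r(q))}>0,\qquad\sum_\ell m_\ell=1,
\]
on both $M$ and $M_0$. Let $Q\in\mathbb N$ be prime to $\omega\omega_0$, and put
\[
t_\ell=\lim_{h\to0}\frac{\tr\big(\chi_\ell^2f(h\Box_b)^2\cos(2\pi\Box_b/Q)\big)}{\tr\big(\chi_\ell^2f(h\Box_b)^2\big)}\le1 .
\]
We compute this by Lemma~\ref{lem:compare} and Corollary~\ref{cor:fourier}, with $|\ell|h$ in place of $h$ and $t=2\pi|\ell|/Q$. If $Q\nmid\ell$, then $t_\ell=0$ on both manifolds. If $Q\mid\ell$, then $t_\ell$ is the mean of the real part of the normalized trace of $\cU^{|\ell|/Q}$, where $\cU$ is the holonomy of that level. In particular $t_\ell$ does not depend on $N$ or $f$. On $M_0$, the eigenvalues on level $\ell$ are multiples of $\ell$, so there $t_\ell=1$ whenever $Q\mid\ell$.

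For small $h$, the trace of $f(h\Box_b)^2\cos(2\pi\Box_b/Q)$ is the same on $M$ and $M_0$. Since $1-\sum\chi_\ell^2\ge-O(h^\infty)$, the numbers $t_\ell$ of $M$ satisfy
\[
\sum_{|\ell|\le N,\ Q\mid\ell}m_\ell(1-t_\ell)\le2\sum_{|\ell|>N}m_\ell .
\]
Letting $N\to\infty$, we get $t_\ell=1$, and hence $\cU^{|\ell|/Q}=I$, whenever $Q\mid\ell$. Apply this with $\ell=Q=q$, and with $\ell=-(q+n)$ and $Q=(q+n)/(n+1)$.
\end{proof}

\begin{lemma}\label{lem:path}
The hypothesis of Proposition~\ref{prop:identity} holds for all large $q$ as in Lemma~\ref{lem:ends}.
\end{lemma}
\begin{proof}
The fiber $V_x$ is the space of holomorphic sections of $\mathcal O(q)$ on $\mathbb P(T^{0,1}_xM)$. For a smooth function $F$ on the connected manifold $\mathbb P(T^{0,1}M)$, let $T_q(F)$ be the fiberwise Berezin--Toeplitz operator. By \cite{BMS,BMMP}, $\|T_q(F)\|\to\sup|F|$, and
\[
T_q(F)T_q(F')=T_q(FF')+O(q^{-1}),\qquad iq[T_q(F),T_q(F')]=T_q(\{F,F'\})+O(q^{-1})
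\]
in norm, uniformly on bounded sets of $C^\infty$. Here $\{\,,\}$ is the suitably normalized Fubini--Study bracket. (For $n=1$ the fibers are points, and all this is trivial.)

On polynomials, $\cR$ is a sum of terms $zz\partial\partial$ and $z\partial$ with coefficients independent of $q$. Moving the derivatives to the left shows that $\cR=q^2T_q(H_q)$, where $H_q=H+O(q^{-1})$ in $C^\infty$ for a real function $H$. Therefore
\[
i[\cK_0,T_q(F)]=T_q(\mathcal XF)+O(q^{-1}),
\]
where the vector field $\mathcal X$ is the horizontal lift of $T$ plus $\{H,\cdot\}$. Let $\Psi_t$ be its flow. Duhamel's formula gives
\[
e^{it\cK_0}(\cR/b)\,e^{-it\cK_0}=T_q(H\circ\Psi_t)+O(q^{-1}),\qquad0\le t\le2\pi.
\]
By \eqref{e:path}, the unitary endomorphism $Y(t)=e^{it\cK_\sigma}e^{-it\cK_0}$ thus solves $\dot Y=-in\nu\,Y\,T_q(H\circ\Psi_t)+O(q^{-1})$. Since $\cU_0=I$, we conclude that, uniformly in $\sigma$,
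\[
\cU_\sigma=Y(2\pi)=T_q(e^{-i\nu(\sigma)G})+O(q^{-1}),\qquad G=n\int_0^{2\pi}H\circ\Psi_t\,dt .
\]
The function $G$ does not depend on $q$. Since $\cU_n^{n+1}=I$ for infinitely many $q$, we have $e^{i(n+1)G}=1$. So $G$ is a constant $2\pi c$ with $(n+1)c\in\ZZ$, and $e^{2\pi ic\nu}\cU_\sigma=I+O(q^{-1})$. At $\sigma=n$, the $(n+1)$st power of this endomorphism is $I$. Hence the endomorphism itself is $I$ when $q$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that $\mathcal V=\mathcal E=\mathcal S=\mathcal A=0$. For $n=1$ this is Theorem~\ref{thm:three}, so let $n\ge2$. By Lemma~\ref{lem:path}, \eqref{e:identity} holds for infinitely many $q$. Therefore
\begin{equation}\label{e:two}
\mathcal S=\frac{n^2(n+3)}{(n+1)(n+2)}\,\mathcal E,\qquad 2n\mathcal V+\mathcal A=\frac{2(n^2-2)}{(n+1)^2(n+2)}\,\mathcal E .
\end{equation}

Let $\delta(q,\sigma)$ be the difference of the values of $c_2(q,\sigma)$ on $M$ and $M_0$. It is obtained from $c_2(q,\sigma)$ by replacing $\av{\varrho^2}$ with $\mathcal V$. Comparing with \eqref{e:C2}, we see that $\partial_\sigma\delta=-(n-1)C_2$. By the symmetry used in the proof of Theorem~\ref{thm:trace},
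\[
\delta(q,0)=\delta(q,n)=\delta(-n-q,0)
\]
for infinitely many $q$, and hence identically. Now $\delta(q,0)$ is a Laurent polynomial of degree at most two. By this symmetry it has no pole at $0$, and it has the form $\gamma_0-\gamma b_1$. Reading off the coefficient of $q^2$ and using \eqref{e:two},
\begin{equation}\label{e:gamma}
\gamma=\frac{3(n+1)\,\mathcal S}{(n+2)(n+3)}+\frac{6n\,\mathcal E}{(n+2)^2}-\frac{3(n-1)}2\mathcal A=\frac{3n}{n+2}\mathcal E-\frac{3(n-1)}2\mathcal A .
\end{equation}

The coefficients of $q^{n-1}$ and $q^{n-2}$ in $(n-1)!\,r(q)$ are $1$ and $\binom n2$. In $(n-1)!\,r(q)b_1$ they are
\[
\frac{(n-1)(3n+2)}{24}\qquad\text{and}\qquad\binom n2\frac{(n+1)(n-2)}{24}.
\]
The last assertion of Theorem~\ref{thm:trace} therefore gives $\gamma_0=\frac{(n+1)(n-2)}{24}\gamma$. (This can also be checked directly from \eqref{e:two}.) Since $M$ and $M_0$ have the same $a_2$,
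\[
\gamma\,\cZ(P)=0,\qquad P=q^{1-n}r(q)\Big(\frac{(n+1)(n-2)}{24}-b_1\Big).
\]
The Laurent polynomial $P$ has rational coefficients and constant term $-n^2/(12\,(n-1)!)$. By \eqref{e:pi}, $\gamma=0$. On the other hand, \eqref{e:two} implies $\mathcal A\le\frac{2}{n+2}\mathcal E$, so \eqref{e:gamma} gives $\gamma\ge\frac3{n+2}\mathcal E$. Hence $\mathcal E=0$, and the claim follows from \eqref{e:two}.

Thus $M$ has zero pseudohermitian torsion and the curvature tensor of the sphere. Its Tanaka--Webster connection is complete, with parallel curvature and torsion tensors. By the Cartan--Ambrose--Hicks theorem, the universal cover of $(M,\theta)$ is $(\Sph^{2n+1},\theta_0)$. The deck group $\Gamma'$ preserves this structure, so it lies in $U(n+1)$. Finally, $1/|\Gamma'|=\av1=1/|\Gamma|$.
\end{proof}

\end{document}
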